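\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\newcommand{\h}{{\sf h}}
\newcommand{\HH}{\mathscr H}
\newcommand{\Ch}{{\sf Ch}}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\mathrm e}
\newcommand{\ev}{{\sf e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ppi}{\boldsymbol\pi}
\newcommand{\wg}[1]{|D#1|_w}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
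\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Def}{Def}

\title{Wasserstein contraction of the heat flow and Riemannian\\ Ricci curvature lower bounds in metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ambrosio, Gigli, Mondino and Rajala characterized $RCD(K,\infty)$ spaces by the evolution variational inequality for the entropy. That inequality implies that the heat flow contracts the distance $W_2$. We prove that contraction is already sufficient: a metric measure space with the Sobolev-to-Lipschitz property is $RCD(K,\infty)$ if and only if its heat flow, which is not assumed to be linear, is $K$-contractive in $W_p$ for some $p\in[2,\infty]$. The main step holds in every metric measure space: if the heat flow is Lipschitz from $W_\infty$ to $W_1$, with any fixed constant, along a sequence of times tending to zero, then the Cheeger energy is quadratic. Among spaces satisfying $CD(K',\infty)$ for some $K'$, we obtain the characterization for all $p\in[1,\infty]$, including the endpoint $p=1$.
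\end{abstract}

\tableofcontents

\section{Introduction}

The class of $RCD(K,\infty)$ spaces was introduced by Ambrosio, Gigli and Savar\'e \cite{AGSb} for finite reference measures. Ambrosio, Gigli, Mondino and Rajala extended it to the setting adopted throughout this paper: $(X,\sfd)$ is complete and separable, and $\mm$ is a Borel measure with full support, finite on bounded sets. Their main result is the following.

\begin{theorem}[{\cite[Theorem~6.1]{AGMR}}]\label{thm:old}
The following three conditions are equivalent, and define $RCD(K,\infty)$ spaces.
\begin{enumerate}
\item[(a)] $CD(K,\infty)$ holds and the $W_2$-gradient flow of the entropy is additive.
\item[(b)] $CD(K,\infty)$ holds and the Cheeger energy $\Ch$ is quadratic.
\item[(c)] $X$ is a length space, $\mm$ has at most Gaussian volume growth, and the entropy has an $EVI_K$ gradient flow from every point of $\mathscr P_2(X)$.
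\end{enumerate}
\end{theorem}

The aim of this paper is to replace additivity in (a), and $EVI_K$ in (c), by Lipschitz bounds on the heat flow. Let $\h_t$ be the $L^2$-gradient flow of $\Ch$, which exists on every metric measure space and is in general nonlinear. Let $\mathcal A$ be the set of probability densities in $L^2(X,\mm)$ with bounded support. We say that $\h_t$ is \emph{$K$-contractive in $W_p$} if it maps $\mathcal A$ to probability densities and
\begin{equation}\label{eq:contr}
W_p\bigl((\h_tf_0)\mm,(\h_tf_1)\mm\bigr)\le\e^{-Kt}W_p(f_0\mm,f_1\mm)\qquad\forall f_0,f_1\in\mathcal A,\ t>0.
\end{equation}
For any $p\in[1,\infty]$ and $K\in\R$, this implies a much weaker property: there are $C_*<\infty$ and times $t_n\downarrow0$ such that
\begin{equation}\label{eq:L}\tag{L}
\Bigl|\int_X\varphi\,(\h_{t_n}f_0-\h_{t_n}f_1)\,\d\mm\Bigr|\le C_*\Lip(\varphi)\,W_\infty(f_0\mm,f_1\mm)
\end{equation}
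for all $n$, all $f_0,f_1\in\mathcal A$ and all Lipschitz $\varphi$ with bounded support. Our first result needs no assumption on curvature, dimension or volume growth.

\begin{theorem}\label{thm:linear}
If \eqref{eq:L} holds, then $\Ch$ is a quadratic form, and hence $\h_t$ is linear.
\end{theorem}

Recall that $X$ has the \emph{Sobolev-to-Lipschitz property} if every Sobolev function $f$ with $\wg f\le1$ has a $1$-Lipschitz representative.

\begin{theorem}\label{thm:main}
For every $K\in\R$ the following are equivalent.
\begin{enumerate}
\item[(i)] $(X,\sfd,\mm)$ is an $RCD(K,\infty)$ space.
\item[(ii)] $CD(K,\infty)$ and \eqref{eq:L} hold.
\item[(iii)] The Sobolev-to-Lipschitz property holds, and $\h_t$ is $K$-contractive in $W_p$ for some $p\in[2,\infty]$.
\item[(iv)] $CD(K',\infty)$ holds for some $K'\in\R$, and $\h_t$ is $K$-contractive in $W_p$ for some $p\in[1,\infty]$.
\end{enumerate}
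\end{theorem}

We do not know whether (iii) can be extended to $p<2$; see Remark~\ref{rem:open}.

On Riemannian manifolds, the equivalence of \eqref{eq:contr} with ${\rm Ric}\ge K$ is the theorem of von Renesse and Sturm \cite{vRS}. Savar\'e \cite{Sav} proved \eqref{eq:contr} in $RCD(K,\infty)$ spaces for all $p$. The nonsmooth converse statements that we know of all assume that $\Ch$ is quadratic. Under this assumption the case $p=2$ is due to Ambrosio, Gigli and Savar\'e \cite{AGSbe}, using Kuwada's duality \cite{Kuw}. Picerni \cite{Pic} recently showed that their volume growth hypothesis is redundant. Exponents $p\in(1,\infty)$ were treated by Han \cite{Han}, in dual form and under a second order regularity assumption, and by Braun, Habermann and Sturm \cite{BHS} in spaces already known to be $RCD(K',\infty)$. These converses do not cover $p=1$.

Without the quadratic assumption, Ohta and Sturm \cite{OS} proved that \eqref{eq:contr} with $p=2$ fails on $\R^n$ with a strongly convex non-Euclidean norm. Ohta and Zhao \cite{OZ} ask whether weaker contraction estimates survive in Finsler geometry. For the heat flow of a symmetric distance, Theorem~\ref{thm:linear} excludes every Lipschitz estimate that is uniform for small times. A different criterion for $\Ch$ to be quadratic, based on Wasserstein barycenters in finite dimension, was recently found by Han and Liu \cite{HL}.

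Let us describe the proofs informally. In a non-Euclidean normed plane the gradient of a periodic function need not have mean zero, because it depends nonlinearly on the differential. A related observation underlies the example in \cite{OS}. As a result, a decaying oscillation transports mass in a definite direction; we call the total transport its \emph{drift}. The rescaling $\sigma\mapsto n\sigma(n\,\cdot)$ changes neither the drift nor the transport cost of creating the oscillation. When many oscillations are superposed at separated scales, their drifts add up, while the cost can be made to grow sublinearly. This contradicts any Lipschitz bound. To carry the argument to $X$, we compose periodic functions with $g/\eps$, where $g:X\to\R^2$ is a Lipschitz map whose components violate the parallelogram law.

The endpoint $p=1$ needs a different idea, since $W_1$-contraction only controls Lipschitz constants. From the Hopf--Lax evolution of a Kantorovich potential we build a $1$-Lipschitz function, by a Gaussian average of hitting times. Stein's method shows that along a geodesic the heat semigroup acts on the two in the same way, up to an error $o(t)$. Level sets of Hopf--Lax evolutions were used to pass from linear to quadratic cost by Cavalletti and Milman \cite{CM}, in finite dimension and by other means.

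Section~\ref{sec:prel} collects known results. Section~\ref{sec:torus} studies the drift on the torus, and Section~\ref{sec:linear} proves Theorem~\ref{thm:linear}. Section~\ref{sec:W1} treats the exponent $p=1$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:equiv}, and Section~\ref{sec:last} contains consequences and comments on the hypotheses.

\section{Preliminaries}\label{sec:prel}

In this section we fix the notation and state the results used later. We write $|Df|$ for the slope of $f$, $\Lip_b(X)$ for the bounded Lipschitz functions and $\Lip_{bs}(X)$ for those with bounded support.

\subsection{Weak gradients and the heat flow}

A \emph{test plan} is a probability measure $\ppi$ on $AC^2([0,1];X)$ with $\iint_0^1|\dot\gamma_s|^2\,\d s\,\d\ppi<\infty$ whose time marginals are bounded by a fixed multiple of $\mm$. Test plans define the minimal weak upper gradient $\wg f$, the energy $\Ch(f)=\frac12\int\wg f^2\,\d\mm$, and its domain $W^{1,2}\subset L^2(X,\mm)$. We use the following facts from \cite{AGSa,AGSd} and, for the last one, \cite{Gig}.
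\begin{enumerate}
\item[(S1)] $\wg f=0$ $\mm$-a.e.\ on the preimage under $f$ of a Lebesgue negligible set.
\item[(S2)] If $f_n\to f$ in $L^2$ and $\wg{f_n}\le G_n\rightharpoonup G$ in $L^2$, then $\wg f\le G$.
\item[(S3)] For $f\in W^{1,2}$ there are $f_n\in\Lip_{bs}(X)$ with $f_n\to f$ and $|Df_n|\to\wg f$ in $L^2$.
\item[(S4)] There are an $L^2$-normed module $L^2(T^*X)$ and a linear map $\d:W^{1,2}\to L^2(T^*X)$ with $|\d f|=\wg f$, satisfying the Leibniz and chain rules.
\end{enumerate}
The heat flow is homogeneous: $\h_t(cf)=c\,\h_tf$. By \cite[Proposition~4.15]{AGSa}, for a.e.\ $t>0$ the curve $w_t=\h_tw_0$ satisfies
\begin{equation}\label{eq:ibp}
\Bigl|\int_Xf\,\partial_tw_t\,\d\mm\Bigr|\le\int_X\wg f\wg{w_t}\,\d\mm\quad\forall f\in W^{1,2},\qquad
\int_Xw_t\,\partial_tw_t\,\d\mm=-\int_X\wg{w_t}^2\,\d\mm.
\end{equation}

\subsection{$RCD(K,\infty)$ spaces}

\begin{theorem}[\cite{AGSbe,Pic}]\label{thm:BE}
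Assume that $\Ch$ is quadratic, that the Sobolev-to-Lipschitz property holds, and that
\begin{equation}\label{eq:BE}
\wg{\h_tf}^2\le\e^{-2Kt}\h_t(\wg f^2)\quad\mm\text{-a.e.},\qquad\forall f\in W^{1,2},\ t>0.
\end{equation}
Then $(X,\sfd,\mm)$ is an $RCD(K,\infty)$ space.
\end{theorem}

This is proved in \cite{AGSbe} when $\mm$ has at most Gaussian growth. We use \cite{Pic} only to omit that hypothesis from Theorem~\ref{thm:main}(iii).

Conversely, an $RCD(K,\infty)$ space is a length space with the Sobolev-to-Lipschitz property, and \eqref{eq:contr} holds for all $p\in[1,\infty]$ \cite{AGMR,AGSb,Sav}. The heat flow extends to a continuous $K$-contractive semigroup $\HH_t$ on $(\mathscr P_2(X),W_2)$, with $\HH_t\mu=\int\HH_t\delta_x\,\d\mu(x)$ and $\HH_t\delta_x\ll\mm$ for $t>0$. For bounded Borel $f$, the function $P_tf(x):=\int f\,\d\HH_t\delta_x$ is Lipschitz. With $I_K(t):=\int_0^t\e^{Ks}\,\d s$, we have
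\begin{align}
|DP_tf|&\le\e^{-Kt}P_t|Df|,&P_t(f^2)-(P_tf)^2&\le2I_{-2K}(t)P_t(|Df|^2),\label{eq:grad}\\
2I_{2K}(t)|DP_tf|^2&\le P_t(f^2)-(P_tf)^2,&(P_tf(x))^2&\le P_t(f^2)(y)\exp\frac{\sfd^2(x,y)}{2I_{2K}(t)}.\label{eq:rev}
\end{align}
Here $f\in\Lip_b(X)$ in \eqref{eq:grad}, and $f$ is bounded and Borel in \eqref{eq:rev}. The gradient bound is from \cite{Sav}, the local Poincar\'e and reverse Poincar\'e inequalities are from \cite[Corollary~2.3]{AGSbe}, and Wang's Harnack inequality is proved in this setting in \cite{Li}. They hold at every point, since the right hand sides are continuous, and in these spaces a continuous bound on the weak gradient also bounds the slope \cite{AGSbe}.

\subsection{The Hopf--Lax evolution}

For $\varphi\in\Lip_b(X)$ and $s>0$ let $Q_s\varphi(x):=\inf_y\{\varphi(y)+\sfd^2(x,y)/2s\}$. Set also $Q_0\varphi:=\varphi$ and $Q_{-s}\varphi:=-Q_s(-\varphi)$. Then $|Q_s\varphi|\le\sup|\varphi|$, the function $Q_s\varphi$ is $2\Lip(\varphi)$-Lipschitz, and $s\mapsto Q_s\varphi(x)$ is nonincreasing and $2\Lip(\varphi)^2$-Lipschitz. Moreover \cite[Section~3]{AGSa},
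\begin{equation}\label{eq:HJ}
\partial_sQ_s\varphi(x)+\tfrac12|DQ_s\varphi|^2(x)\le0\qquad\text{for every $x$ and a.e.\ }s>0.
\end{equation}
In a length space we also have
\begin{equation}\label{eq:HL}
Q_{s'}\varphi(x')-Q_s\varphi(x)\le\frac{\sfd^2(x,x')}{2(s'-s)}\qquad\text{for all real }s<s'.
\end{equation}
When $ss'\ge0$ this follows from the triangle inequality. When $s<0<s'$, use the same point $y$ in both definitions, chosen to divide an almost minimizing curve from $x$ to $x'$ in the ratio $|s|:s'$.

\section{The drift of the heat flow on normed tori}\label{sec:torus}

This section concerns the heat flow of a norm on $\T=\R^2/\Z^2$. Its goal is Proposition~\ref{prop:unbounded}. The norm is allowed to be neither smooth nor strictly convex, since we have no control on the norms that arise from $X$.

We write $\|\cdot\|$ for the norm of $L^2(\T)$, and $L^2_0$ for the functions of mean zero. Let $N$ be a norm on $\R^2$ with dual norm $N^*$, and set $H=N^2/2$ and $H^*=(N^*)^2/2$. Then $z\in\partial H(\xi)$ if and only if $N^*(z)=N(\xi)$ and $z\cdot\xi=N(\xi)^2$. The points where $H$ is not differentiable are nonzero and lie on countably many lines through the origin. We call $N$ \emph{generic} if $H$ is differentiable at every point of $\Q^2$, and \emph{Euclidean} if $H$ is a quadratic form.

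\subsection{Uniqueness of the flux}

A \emph{pair} on $[0,T]$ consists of $U\in L^2(0,T;H^1(\T))$ and $z\in L^2((0,T)\times\T;\R^2)$ with $\partial_tU=\dv z$. Then $U\in C([0,T];L^2)$, and we define
\begin{equation}\label{eq:def}
\Def_N(U,z):=\int_0^T\!\!\int_\T\bigl(H(\nabla U)+H^*(z)\bigr)+\tfrac12\|U_T\|^2-\tfrac12\|U_0\|^2.
\end{equation}
This equals $\iint(H(\nabla U)+H^*(z)-z\cdot\nabla U)$. Hence it is nonnegative, and it vanishes exactly when $z\in\partial H(\nabla U)$ a.e. In that case we call $(U,z)$ a \emph{solution} and $z$ its \emph{flux}.

By the chain rule for subdifferentials in $L^2(0,T;H^1)$, the $L^2$-gradient flow of $\int H(\nabla U)$ provides a solution for every $U_0\in L^2$. It satisfies $\partial_tU_t\in L^2$ for a.e.\ $t$. If $z\in\partial H(\xi)$ and $z'\in\partial H(\xi')$, then $(z-z')\cdot(\xi-\xi')\ge(N^*(z)-N^*(z'))^2$. Thus any two solutions satisfy
\begin{equation}\label{eq:mono}
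\tfrac12\|U_T-U'_T\|^2+\int_0^T\|N^*(z_t)-N^*(z'_t)\|^2\,\d t\le\tfrac12\|U_0-U'_0\|^2,
\end{equation}
and $U$ is determined by $U_0$. For $U_0\in L^2_0$, the Poincar\'e inequality and \eqref{eq:mono} with $U'=0$, applied on unit time intervals, give
\begin{equation}\label{eq:decay}
\|U_T\|+\int_T^\infty\|z_t\|\,\d t\le C\e^{-cT}\|U_0\|.
\end{equation}
The constants $c,C>0$ depend only on upper and lower bounds for $N$ on the unit circle.

\begin{lemma}\label{lem:flux}
Let $N$ be generic and $U\in H^1(\T)$. If $z,z'\in\partial H(\nabla U)$ a.e.\ and $\dv z=\dv z'\in L^2$, then $z=z'$. In particular, the flux of a solution is determined by its initial datum.
\end{lemma}

\begin{proof}
Put $w=z-z'$, so that $\dv w=0$ and $w\cdot\nabla U=0$. Write $\delta_hF=F(\cdot+h)-F$. The two functions
\[
(z(\cdot+h)-z)\cdot\delta_h\nabla U,\qquad(z(\cdot+h)-z')\cdot\delta_h\nabla U
\]
are nonnegative by monotonicity of $\partial H$. Both have integral $-\int\delta_h(\dv z)\,\delta_hU=o(|h|)$. Taking their difference gives $\|w\cdot\delta_h\nabla U\|_{L^1}=o(|h|)$.

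Let $U^\eta=U*\varrho_\eta$ be a standard mollification. Then
\[
w\cdot\nabla\partial_iU^\eta=\int(w\cdot\delta_{-h}\nabla U)\,\partial_i\varrho_\eta(h)\,\d h\longrightarrow0\quad\text{in $L^1$ as }\eta\downarrow0.
\]
For $F\in C^1_c(\R^2)$ it follows that $\dv(F(\nabla U^\eta)w)\to0$ in $L^1$, so $\dv(F(\nabla U)w)=0$. By bounded pointwise approximation, this also holds when $F$ is the indicator of a line $\R\xi$.

Now $w$ vanishes where $H$ is differentiable at $\nabla U$. It is therefore enough to consider countably many lines $\R\xi$, none of which contains a nonzero point of $\Z^2$. For such a line, $1_{\{\nabla U\in\R\xi\}}w=a\,\xi^\perp$ with $\xi^\perp\cdot\nabla a=0$. By Fourier series, $a$ is constant. If $a\ne0$, then $\nabla U\in\R\xi$ a.e., so $U$ is constant for the same reason, and $w=0$. Thus $a=0$.
\end{proof}

\subsection{Properties of the drift}

Let $N$ be generic, let $\sigma\in L^2_0$, and let $z$ be the flux of the solution starting from $\sigma$. We define
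\[
\D^T_N(\sigma):=\int_0^T\!\!\int_\T z\,\d y\,\d t\in\R^2,\qquad\D_N(\sigma):=\lim_{T\to\infty}\D_N^T(\sigma),
\]
and call $\D_N(\sigma)$ the \emph{drift} of $\sigma$. Clearly $\D_N(c\sigma)=c\,\D_N(\sigma)$ for all $c\in\R$.

\begin{lemma}\label{lem:cont}
(a) The drift is jointly continuous in $\sigma\in L^2_0$ and in the generic norm $N$.

(b) Let $A$ be a rotation and $q\ge1$ an integer such that $qA$ has integer entries. Then $N_A:=N(A^{\sf T}\cdot)$ is generic and $\D_N(q\sigma(qA\,\cdot))=A^{\sf T}\D_{N_A}(\sigma)$.
\end{lemma}

\begin{proof}
(a) Let $N_n\to N$ and $\sigma_n\to\sigma$. The corresponding solutions on $[0,T]$ are bounded, and their defects with respect to $N$ tend to zero. By lower semicontinuity in \eqref{eq:def}, every weak limit point is a solution for $N$ starting from $\sigma$. Lemma~\ref{lem:flux} identifies its flux, and \eqref{eq:decay} controls the remaining times.

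(b) If $(U,z)$ is a solution for $N_A$, then $qU_{q^2t}(qAy)$ is a solution for $N$ with flux $q^2A^{\sf T}z_{q^2t}(qAy)$.
\end{proof}

\begin{lemma}[Additivity at separated scales]\label{lem:add}
For $f,\sigma\in L^2_0$,
\[
\lim_{n\to\infty}\D_N\bigl(f+n\sigma(n\,\cdot)\bigr)=\D_N(f)+\D_N(\sigma).
\]
\end{lemma}

\begin{proof}
Let $(U,z)$ start from $\sigma$, and let $(u^n,z^n)$ start from $f+n\sigma(n\,\cdot)$. Put $\zeta^n_\tau=n^{-2}z^n_{\tau/n^2}$. Comparing $u^n$ with the solution $nU_{n^2t}(n\,\cdot)$ in \eqref{eq:mono} gives
\begin{equation}\label{eq:close}
\|u^n_{\tau/n^2}-nU_\tau(n\,\cdot)\|\le\|f\|,\qquad
\int_0^\infty\|N^*(\zeta^n_\tau)-N^*(z_\tau(n\,\cdot))\|^2\,\d\tau\le\frac{\|f\|^2}{2n^2}.
\end{equation}
We claim that $Z_n:=\int_0^n\zeta^n_\tau\,\d\tau=\int_0^{1/n}z^n_t\,\d t$ converges in distributions to the constant $\D_N(\sigma)$.

Fix $T>0$ and a smooth $\chi\ge0$ with $\int\chi=1$. Let $M_na(y):=n^{-2}\sum_{nx=y}a(x)$, and let $\tilde z$ be a weak limit point of $M_n(\chi\zeta^n)$ in $L^2((0,T)\times\T)$. Test the equation for $u^n$ with $\chi(x)\psi(n^2t,nx)$, where $\psi$ is smooth, and use the first bound in \eqref{eq:close}. In the limit we get $\partial_\tau U=\dv\tilde z$. By the Cauchy--Schwarz inequality,
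\[
H^*(M_n(\chi\zeta^n))\le M_n\chi\cdot M_n(\chi H^*(\zeta^n)),
\]
and $M_n\chi\to1$ uniformly. The second bound in \eqref{eq:close} therefore yields $\iint H^*(\tilde z)\le\iint H^*(z)$. Hence $\Def_N(U,\tilde z)\le0$, and $\tilde z=z$ by Lemma~\ref{lem:flux}. This shows that $\int_0^T\!\int\chi\zeta^n\to\D_N^T(\sigma)$. By \eqref{eq:decay} and \eqref{eq:close},
\[
\int_T^n\|\zeta^n_\tau\|\,\d\tau\le C\e^{-cT}\|\sigma\|+Cn^{-1/2}\|f\|,
\]
and the claim follows.

Since $n\sigma(n\,\cdot)\to0$ in distributions, the claim implies that $u^n_{1/n}=f+n\sigma(n\,\cdot)+\dv Z_n$ tends to $f$ in distributions. Also $\|u^n_{1/n}\|\le\|f\|+Cn\e^{-cn}\|\sigma\|$, so the convergence is strong in $L^2$. Finally $\D_N(u^n_0)=\int Z_n+\D_N(u^n_{1/n})$, and Lemma~\ref{lem:cont}(a) concludes the proof.
\end{proof}

\begin{lemma}\label{lem:nonzero}
If $N$ is generic and $\D_N\equiv0$, then $N$ is Euclidean.
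\end{lemma}

\begin{proof}
Let $(U,z)$ start from $U_0\in H^1\cap L^2_0$. The energy $E(t)=\int H(\nabla U_t)$ is nonincreasing and continuous at $0$. The field $\bar z=\frac1t\int_0^tz_s\,\d s$ has mean $(\D_N(U_0)-\D_N(U_t))/t=0$. By convexity $\int H^*(\bar z)\le E(0)$. Moreover,
\[
\int\bar z\cdot\nabla U_0=\frac1t\int U_0(U_0-U_t)\ge\frac{\|U_0\|^2-\|U_t\|^2}{2t}=\frac2t\int_0^tE(s)\,\d s.
\]
Integrating $H(\nabla U_0+\xi)\ge\bar z\cdot(\nabla U_0+\xi)-H^*(\bar z)$ and letting $t\downarrow0$, we obtain
\begin{equation}\label{eq:mean}
\int H(\nabla U_0+\xi)\ge\int H(\nabla U_0)\qquad\forall\xi\in\R^2,\ U_0\in H^1(\T).
\end{equation}

Fix rational $a,b>0$. Let $Y_1$ be periodic, with slope $1$ on $(0,\frac12)$ and $-1$ on $(\frac12,1)$. Let $Y_2$ be periodic and piecewise affine, with slopes $a$ and $-b$. Apply \eqref{eq:mean} to $\xi=(0,s)$ and
\[
U_0=Y_1(y_1)+n^{-1}\chi(y_1)Y_2(ny_2),
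\]
with $\chi$ smooth. Let $n\to\infty$, and then let $\chi\to1_{(0,1/2)}$ boundedly. Write $k(s)=H(1,s)$. Since $H$ is even, we find that
\[
s\longmapsto k(-s)+\frac{b\,k(a+s)+a\,k(-b+s)}{a+b}
\]
is minimal at $s=0$. As $k$ is differentiable at rational points,
\[
\frac{k'(a)-k'(0)}a=\frac{k'(0)-k'(-b)}b.
\]
Thus $k'$ is affine on $\Q$. By convexity $k$ is a polynomial of degree at most two, so $H(\xi)=\xi_1^2k(\xi_2/\xi_1)$ is a quadratic form.
\end{proof}

\subsection{Unboundedness of the drift}

\begin{proposition}\label{prop:unbounded}
If $N$ is generic and not Euclidean, then
\[
\sup\bigl\{|\D_N(\dv B)|:\ B\in C^\infty(\T;\R^2),\ |B|\le1\bigr\}=\infty.
\]
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:cont} and~\ref{lem:nonzero} there are a unit vector $v$ and a trigonometric polynomial
\begin{equation}\label{eq:trig}
\sigma(y)=\sum_{k\ne0}2\pi|k|\,c_k\cos(2\pi k\cdot y+\alpha_k),\qquad c_k\ge0,\quad\sum_kc_k=1,
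\end{equation}
with $v\cdot\D_N(\sigma)=2\kappa>0$. Suppose that $S:=\sup v\cdot\D_N(\dv B)$ is finite, where $B$ ranges over the fields in the statement.

Fix an integer $m$. Rotations with rational entries are dense, so Lemma~\ref{lem:cont} gives polynomials $\sigma_j=q\sigma(qA_j\,\cdot)$, $j=1,\dots,m$, with $v\cdot\D_N(\sigma_j)\ge\kappa$. They are again of the form \eqref{eq:trig}. We choose the rotations so that no frequency of $\sigma_i$ is parallel to a frequency of $\sigma_j$ when $i\ne j$.

Let $B$ be smooth with $|B|\le1$, and let $\delta>0$. We shall write $n\sigma_j(n\,\cdot)$ as the divergence of a field that is almost orthogonal to $B$, except where $B$ is almost parallel to a frequency of $\sigma_j$. For a frequency $k$ of $\sigma_j$, set $\omega=k/|k|$, $\vartheta=2\pi nk\cdot y+\alpha_k$ and
\[
\lambda=-\frac{(B\cdot\omega)(B\cdot\omega^\perp)}{(B\cdot\omega^\perp)^2+\delta^2},\qquad
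F_k=\omega\sin\vartheta-\frac{\nabla^\perp(\lambda\cos\vartheta)}{2\pi n|k|}=(\omega+\lambda\omega^\perp)\sin\vartheta+O(1/n).
\]
The field $F_{j,n}=\sum_kc_kF_k$ satisfies $\dv F_{j,n}=n\sigma_j(n\,\cdot)$ and $|F_{j,n}|\le1+\delta^{-1}+O(1/n)$. In addition,
\[
|B\cdot F_{j,n}|\le b_j+O(1/n),\qquad b_j:=\max_k\frac{|B|\,\delta^2}{(B\cdot\omega^\perp)^2+\delta^2},
\]
where the maximum is over the frequencies of $\sigma_j$.

We can choose $\delta$, independently of $B$, so that $\sum_jb_j\le2$ everywhere. Indeed, where $|B|\le1/m$ the sum is at most $1$. Elsewhere, for some $\eta>0$ depending only on $m$ and the frequencies, at most one $\sigma_j$ has a frequency with $|B\cdot\omega^\perp|<\eta$. There the sum is at most $1+m\delta^2/\eta^2$.

For $\theta>0$ consider $B+\theta\sum_jF_{j,n_j}$. Let $n_m\to\infty$, then $n_{m-1}\to\infty$, and so on. Lemma~\ref{lem:add} and the definition of $S$ give
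\[
v\cdot\D_N(\dv B)+\theta m\kappa\le S\bigl(1+4\theta+\theta^2m^2(1+\delta^{-1})^2\bigr)^{1/2}.
\]
Take the supremum over $B$, subtract $S$, divide by $\theta$ and let $\theta\downarrow0$. We get $m\kappa\le2S$, which is false for large $m$.
\end{proof}

\section{Linearity of the heat flow}\label{sec:linear}

In this section we prove Theorem~\ref{thm:linear}. We first show that rapidly oscillating data on $X$ evolve as on a normed torus. Then we produce such data by perturbations that are small in $W_\infty$.

Let $g=(g_1,g_2)$ with $g_i\in\Lip_{bs}(X)$, and put $\Lambda=\Lip(g)$. For $\mm$-a.e.\ $x$, the formula
\[
N_x(q):=\wg{(q\cdot g)}(x),\qquad q\in\Q^2,
\]
extends to a seminorm $N_x\le\Lambda|\cdot|$ on $\R^2$, which vanishes for $x\notin\supp g$.

\subsection{Oscillating initial data}

Let $E\subset\supp g$ be a Borel set on which $N_x$ is a generic norm, and let $\eps_n\downarrow0$. For $k\in\Z^2\setminus\{0\}$, the image of $\mm|_E$ under $k\cdot g$ is absolutely continuous by (S1). The Riemann--Lebesgue lemma then gives
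\begin{equation}\label{eq:equi}
\int_Ea\,\theta(g/\eps_n)\,\d\mm\longrightarrow\int_Ea\,\d\mm\int_\T\theta\,\d y\qquad\forall a\in L^1(E),\ \theta\in C(\T).
\end{equation}

This allows us to use two-scale convergence \cite{Ngu,All}. If $F^n$ is bounded in $L^2(E)$, then along a subsequence there is $F\in L^2(E\times\T)$ with $\|F\|_{L^2}\le\liminf\|F^n\|_{L^2}$ and
\[
\int_EF^n\,a\,\theta(g/\eps_n)\,\d\mm\longrightarrow\int_E\int_\T F\,a\,\theta\,\d y\,\d\mm\qquad\forall a\in L^2(E),\ \theta\in C(\T).
\]
Indeed, by \eqref{eq:equi} the $L^2(E)$ norm of a finite sum $\sum a_i\theta_i(g/\eps_n)$ tends to the $L^2(E\times\T)$ norm of $\sum a_i\theta_i$. So $F$ is given by a diagonal argument and Riesz's theorem. The same holds with $(0,T)\times E$ in place of $E$.

\begin{proposition}\label{prop:hom}
Let $E_1,\dots,E_J$ be a Borel partition of $E$, and let $\sigma(x,y)=\sum_j1_{E_j}(x)\sigma_j(y)$ with smooth $\sigma_j\in L^2_0$. Let $\rho\in L^2(X,\mm)$, and assume that $w_0^n-\rho-\sigma(\cdot,g/\eps_n)\to0$ in $L^2(X,\mm)$. Then, for every $T>0$,
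\[
\lim_{n\to\infty}\frac1{\eps_n}\int_Xg\,\bigl(\h_{\eps_n^2T}w^n_0-w^n_0\bigr)\,\d\mm=-\int_E\D^T_{N_x}(\sigma(x,\cdot))\,\d\mm(x).
\]
\end{proposition}

\begin{proof}
We write $\eps=\eps_n$, and we may pass to subsequences freely. Put
\[
w^n_\tau=\h_{\eps^2\tau}w^n_0,\qquad v^n_\tau=w^n_\tau-\rho,\qquad G^n_\tau=\eps\wg{w^n_\tau}.
\]
By \eqref{eq:ibp}, $w^n_\tau$ is bounded in $L^2(X)$, $G^n$ is bounded in $L^2((0,T)\times X)$, and
\begin{equation}\label{eq:ibp2}
\Bigl|\int_Xf\,\partial_\tau w^n_\tau\,\d\mm\Bigr|\le\eps\int_X|\d f|\,G^n_\tau\,\d\mm\qquad\forall f\in W^{1,2}.
\end{equation}
In particular $w^n_T-w^n_0\rightharpoonup0$ in $L^2$.

\smallskip\noindent\emph{Step 1: the energy inequality.}
Let $\chi:X\to[0,1]$ be Lipschitz. Combining the identity in \eqref{eq:ibp} with \eqref{eq:ibp2} for $f=(1-\chi)w^n_\tau$, we get
\[
-\int\chi w^n_\tau\,\partial_\tau w^n_\tau\,\d\mm\ge\int\chi(G^n_\tau)^2\,\d\mm-\eps\Lip(\chi)\int|w^n_\tau|G^n_\tau\,\d\mm.
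\]
Integrate in $\tau$, and use $w^n_T-w^n_0\rightharpoonup0$ and \eqref{eq:equi}. This gives
\begin{equation}\label{eq:energy}
\limsup_{n\to\infty}\Bigl(\frac12\int\chi(v^n_T)^2\,\d\mm+\int_0^T\!\!\int\chi(G^n)^2\,\d\mm\,\d\tau\Bigr)\le\frac12\int_E\chi\,\|\sigma(x,\cdot)\|^2\,\d\mm(x).
\end{equation}
Since $\chi$ is arbitrary, every weak limit of $G^n$ vanishes outside $(0,T)\times E$.

\smallskip\noindent\emph{Step 2: the flux.}
For $\psi\in C^1[0,T]$ and $f\in W^{1,2}$ set $\ell_n(\psi\,\d f):=-\iint\psi f\,\partial_\tau w^n$. By \eqref{eq:ibp2} and the Hahn--Banach theorem, $\ell_n$ extends linearly to $L^2(0,T;L^2(T^*X))$ with $|\ell_n(\omega)|\le\eps\iint|\omega|G^n$. Define $Z^n$ by
\[
\iint\xi\cdot Z^n=\eps^{-1}\ell_n(\xi\cdot\d g)\qquad\forall\xi\in L^2((0,T)\times X;\R^2).
\]
Then
\begin{equation}\label{eq:Z}
|q\cdot Z^n|\le N_x(q)\,G^n\quad\forall q\in\Q^2,\qquad\frac1\eps\int_Xg\,(w^n_T-w^n_0)\,\d\mm=-\int_0^T\!\!\int_XZ^n\,\d\mm\,\d\tau.
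\end{equation}
By Step 1 and $\mm(\supp g)<\infty$, the set $X\setminus E$ contributes $o(1)$ to the last integral.

Let $V,Z,\Gamma$ be the two-scale limits of $v^n,Z^n,G^n$ on $(0,T)\times E$, and let $V_T$ be that of $v^n_T$ on $E$. From \eqref{eq:Z} we get $N_x^*(Z)\le\Gamma$. It remains to prove that, for a.e.\ $x\in E$, $(V,Z)(x)$ is the solution for $N_x$ starting from $\sigma(x,\cdot)$.

\smallskip\noindent\emph{Step 3: the equation.}
Let $\theta$ be a trigonometric polynomial, $\chi\in\Lip_{bs}(X)$ and $f=\chi\,\theta(g/\eps)$. Then $\d f=\eps^{-1}\chi\nabla\theta(g/\eps)\cdot\d g+\theta(g/\eps)\,\d\chi$, and therefore
\[
\Bigl[\psi(\tau)\int\chi\,\theta(g/\eps)v^n_\tau\,\d\mm\Bigr]_0^T-\iint\psi'\chi\,\theta(g/\eps)v^n+\iint\psi\chi\nabla\theta(g/\eps)\cdot Z^n\longrightarrow0.
\]
The left hand side is equicontinuous in $\chi\in L^2$, so the convergence holds for every $\chi\in L^2(E)$. Use countably many $\psi$ and $\theta$. For a.e.\ $x\in E$ we find $\partial_\tau V=\dv_yZ$, with initial value $\sigma(x,\cdot)$ and final value $V_T(x,\cdot)$.

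\smallskip\noindent\emph{Step 4: the gradient bound.}
Now take $\psi\ge0$ and $\theta\ge0$, and set
\[
\bar w^n=\int_0^T\psi w^n_\tau\,\d\tau,\qquad F_n=\eps\bar w^n\theta(g/\eps),\qquad\xi_n=\bar w^n\nabla\theta(g/\eps),\qquad R_n=\theta(g/\eps)\int_0^T\psi G^n_\tau\,\d\tau.
\]
Then $F_n\to0$ in $L^2$, and the Leibniz rule gives
\[
\wg{(q\cdot g-F_n)}\le\Lambda1_{\supp g}|q-\xi_n|+R_n\qquad\forall q\in\Q^2.
\]
Let $\xi,R$ be weak limits of $\xi_n,R_n$ in $L^2(X)$. The inequality is preserved by convex combinations. So Mazur's lemma and (S2) give $N_x(q)\le\Lambda|q-\xi(x)|+R(x)$ a.e. Letting $q\to\xi(x)$ yields $N_x(\xi(x))\le R(x)$. On $E$ this reads
\[
N_x\Bigl(\int_0^T\!\!\int_\T\psi V\nabla\theta\Bigr)\le\int_0^T\!\!\int_\T\psi\theta\,\Gamma.
\]
Use countable dense families of nonnegative $\psi$ and $\theta$. For a.e.\ $x\in E$, the distribution $\Gamma-z\cdot\nabla_yV$ is then nonnegative for every $z\in\R^2$ with $N_x^*(z)\le1$. Hence $\nabla_yV$ is a function, and $N_x(\nabla_yV)\le\Gamma$.

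\smallskip\noindent\emph{Step 5: conclusion.}
By Steps 2--4, for a.e.\ $x\in E$ we have a pair $(V,Z)(x)$ with
\[
0\le\Def_{N_x}(V,Z)\le\int_0^T\!\!\int_\T\Gamma^2+\tfrac12\|V_T(x,\cdot)\|^2-\tfrac12\|\sigma(x,\cdot)\|^2.
\]
By \eqref{eq:energy} with $\chi=1$, the integral of the right hand side over $E$ is nonpositive. So the defect vanishes for a.e.\ $x$. The statement follows from Lemma~\ref{lem:flux} and \eqref{eq:Z}.
\end{proof}

\subsection{Perturbations along a test plan}

Call a test plan $\ppi$ \emph{bounded} if its curves lie in a fixed bounded set. Reparametrize each curve by $r=s+\int_0^s|\dot\gamma|$, so that it becomes $1$-Lipschitz on an interval $[0,r_\gamma]$. On $Y=\{(\gamma,r):0\le r\le r_\gamma\}$ consider the finite measure $\nu=\d\ppi\,\d r$ and the evaluation map $\ev:Y\to X$. A prime denotes the derivative in $r$, and we abbreviate $g'=(g\circ\ev)'$.

For a bounded Borel function $a$ on $Y$, define $\Pi a$ by $(\Pi a)\mm=\ev_\sharp(a\nu)$. The density $\Pi1$ has bounded support. It belongs to $L^2$, because
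\[
\int f\circ\ev\,\d\nu=\iint_0^1f(\gamma_s)(1+|\dot\gamma_s|)\,\d s\,\d\ppi\le C\|f\|_{L^2}.
\]
Moreover $|\Pi a|\le\|a\|_\infty\Pi1$. Consequently, if $a_n\to a$ in $L^1(\nu)$ with a uniform bound, then $\Pi a_n\to\Pi a$ in $L^2$. Let $M_{\ppi}$ be the positive semidefinite matrix field with entries $\Pi(g_k'g_l')$.

\begin{lemma}\label{lem:plan}
If $N_x$ is a norm on a set $E_0$ of positive measure, then there is a bounded test plan $\ppi$ such that $M_{\ppi}$ is invertible on a subset of $E_0$ of positive measure.
\end{lemma}

\begin{proof}
Let $F\subset E_0$ have positive measure, and let $\xi$ be a Borel field of unit vectors on $F$. We claim that, for some bounded $\ppi$, $\xi\cdot M_{\ppi}\xi>0$ on a subset of $F$ of positive measure.

Suppose not. Every test plan is exhausted by bounded ones, so for every test plan we have $\xi(\gamma_s)\cdot\frac\d{\d s}g(\gamma_s)=0$ for a.e.\ $(\gamma,s)$ with $\gamma_s\in F$. Hence $q\cdot g$ has a weak upper gradient equal to $\Lambda|q-\xi|$ on $F$. Thus $N_x(q)\le\Lambda|q-\xi(x)|$ a.e.\ on $F$ for all $q\in\Q^2$. This gives $N_x(\xi(x))=0$, a contradiction.

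The claim first provides $\ppi_1$ with $M_{\ppi_1}\ne0$ on a set $F\subset E_0$ of positive measure. Apply it again on $F$, with $\xi$ an eigenvector for the least eigenvalue of $M_{\ppi_1}$, to obtain $\ppi_2$. Then $\ppi=(\ppi_1+\ppi_2)/2$ has the required property.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear}}

Assume \eqref{eq:L}, and suppose that $\Ch$ is not quadratic.

\smallskip\noindent\emph{Choice of $g$ and $E$.}
The parallelogram identity must fail on $\Lip_{bs}(X)$. Otherwise (S3) and lower semicontinuity would give $\Ch(f_1+f_2)+\Ch(f_1-f_2)\le2\Ch(f_1)+2\Ch(f_2)$ on $W^{1,2}$, and applying this to $f_1\pm f_2$ would give equality. So there is $g$ for which $N_x^2$ is not a quadratic form on a set $E_0$ of positive measure. The square of a degenerate seminorm on $\R^2$ is quadratic, hence $N_x$ is a norm on $E_0$.

For each $x\in E_0$, all but countably many rotations make $N_x$ generic. By Fubini's theorem we may rotate $g$ so that $N_x$ is generic a.e.\ on $E_0$. Fix $\ppi$ as in Lemma~\ref{lem:plan}.

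Let $\mathcal B$ be a countable $C^1$-dense subset of $\{B\in C^\infty(\T;\R^2):|B|\le1\}$, containing $0$. By Lemma~\ref{lem:cont}(a), $x\mapsto\D_{N_x}(\dv B)$ is measurable. By Proposition~\ref{prop:unbounded}, there are $i\in\{1,2\}$ and a set $E\subset E_0$ of positive measure on which $N_x$ is generic and
\begin{equation}\label{eq:sup}
\sup_{B\in\mathcal B}\D_{N_x}(\dv B)_i=\infty.
\end{equation}
Shrinking $E$, we may assume that $M_{\ppi}^{-1}$ is bounded on $E$ and that $N_x\ge c|\cdot|$ on $E$ for some $c>0$. Then the field $a:=((1_EM_{\ppi}^{-1})\circ\ev)\,g'$ satisfies $|a|\le A$ for a constant $A$. All these objects are now fixed.

\smallskip\noindent\emph{The perturbation.}
Let $L>0$ be arbitrary. By \eqref{eq:sup} and \eqref{eq:decay}, there are a finite Borel partition $(E_j)$ of $E$, fields $B_j\in\mathcal B$ and $T>0$ such that $\sigma:=\sum_j1_{E_j}\dv B_j$ satisfies
\begin{equation}\label{eq:large}
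\int_E\D^T_{N_x}(\sigma(x,\cdot))_i\,\d\mm\ge L.
\end{equation}
Set $\eps_n=\sqrt{t_n/T}$, with $t_n$ from \eqref{eq:L}.

The fields $a^j=(1_{E_j}\circ\ev)a$ satisfy $\Pi(a^j_kg'_l)=1_{E_j}\delta_{kl}$. Cut them off near the ends of the curves and mollify them in $r$, at a scale tending to zero slowly enough. We obtain fields $a^{j,n}$, smooth in $r$ and vanishing at $r=0$ and $r=r_\gamma$, with
\[
\sum_j|a^{j,n}|\le A,\qquad a^{j,n}\to a^j\ \text{ in }L^1(\nu),\qquad\eps_n\|(a^{j,n})'\|_\infty\to0.
\]
Define $\alpha_n:=\eps_n\sum_ja^{j,n}\cdot B_j(g\circ\ev/\eps_n)$. Then $|\alpha_n|\le A\eps_n$ and, uniformly on $Y$,
\[
\alpha_n'=\sum_{j,k,l}a^{j,n}_k\,g'_l\,\partial_l(B_j)_k(g\circ\ev/\eps_n)+o(1).
\]
Thus $|\alpha_n'|\le R$ for some $R>0$, and $\Pi\alpha_n'-\sigma(\cdot,g/\eps_n)\to0$ in $L^2$.

Put $\rho=R\,\Pi1$ and $w_0^n=\rho+\Pi\alpha_n'$. These are nonnegative $L^2$ functions with bounded support and mass $R\nu(Y)$. On each curve, the nondecreasing map $r\mapsto r+\alpha_n/R$ sends $(1+\alpha_n'/R)\,\d r$ to $\d r$. Hence the $W_\infty$ distance between the normalizations of $w^n_0\mm$ and $\rho\mm$ is at most $A\eps_n/R$.

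\smallskip\noindent\emph{The contradiction.}
By \eqref{eq:L} and the homogeneity of $\h_t$, and by an integration by parts in $r$, we have respectively
\[
\Bigl|\int g_i(\h_{t_n}w^n_0-\h_{t_n}\rho)\,\d\mm\Bigr|\le C_*\Lambda A\nu(Y)\eps_n,\qquad
\Bigl|\int g_i(w^n_0-\rho)\,\d\mm\Bigr|=\Bigl|\int g_i'\alpha_n\,\d\nu\Bigr|\le\Lambda A\nu(Y)\eps_n.
\]
Apply Proposition~\ref{prop:hom} to $w^n_0$, and also to the constant sequence $\rho$ with zero oscillation. Together with \eqref{eq:large}, this gives $L\le(C_*+1)\Lambda A\nu(Y)$. The right hand side does not depend on $L$, a contradiction.\qed

\section{From $W_1$-contraction to $W_2$-contraction}\label{sec:W1}

This section is independent of the previous two. It shows that, once some Riemannian lower bound is known, the optimal bound can be read from Lipschitz constants.

\begin{theorem}\label{thm:W1}
Let $(X,\sfd,\mm)$ be an $RCD(K',\infty)$ space, and assume that
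\begin{equation}\label{eq:lip}
\Lip(P_tu)\le\e^{-Kt}\Lip(u)\qquad\forall u\in\Lip_b(X),\ t>0.
\end{equation}
Then $\h_t$ is $K$-contractive in $W_2$.
\end{theorem}

We shall use Stein's equation for the standard Gaussian measure $\mathcal N$ on $\R$. For a Lipschitz function $f:\R\to\R$, put $\bar f=\int f\,\d\mathcal N$ and
\begin{equation}\label{eq:steinsol}
k(a):=\e^{a^2/2}\int_{-\infty}^a(f(b)-\bar f)\,\e^{-b^2/2}\,\d b.
\end{equation}
By \cite[Lemma~2.4]{CGS},
\begin{equation}\label{eq:stein}
k'(a)-a\,k(a)=f(a)-\bar f,\qquad|k|\le2\Lip(f),\qquad|k'|\le\Lip(f).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:W1}]
Fix $x_0\ne x_1$, and put $r_0=\sfd(x_0,x_1)$ and $W=W_2(\HH_t\delta_{x_0},\HH_t\delta_{x_1})$. The main point is to prove
\begin{equation}\label{eq:claim}
\limsup_{t\downarrow0}\frac{W-r_0}t\le-Kr_0.
\end{equation}
We work along a sequence $t\downarrow0$ realizing the $\limsup$. Constants $C$ do not depend on $t$. We may assume $W\ge r_0-Ct$, since otherwise there is nothing to prove.

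Set $\eps=\sqrt{2t}$ and $r=r_0+t^2$. Choose a $1$-Lipschitz curve $\gamma:[0,r]\to X$ from $x_0$ to $x_1$, and write $\mu_s=\HH_t\delta_{\gamma_s}$ and $\E_sf=\int f\,\d\mu_s$.

\smallskip\noindent\emph{Step 1: a potential with bounded slope.}
Let $f_i=(\sfd(x_i,\cdot)-r_0/2)^+$. The slope of $f_i$ is bounded by the indicator of $\{\sfd(x_i,\cdot)\ge r_0/2\}$, whose $\HH_t\delta_{x_i}$-measure tends to zero. For small $t$ the second moment of $f_i$ is therefore at most twice its variance. The Poincar\'e inequality in \eqref{eq:grad}, applied to truncations, gives $\int f_i^2\,\d\HH_t\delta_{x_i}=o(t)$.

Consider the cost $c=(\sfd^2-((\sfd-2r)^+)^2)/2r$. Since $(\sfd(x,y)-2r)^+\le f_0(x)+f_1(y)$, the optimal $c$-cost from $\mu_0$ to $\mu_r$ is at least $W^2/2r-o(t)$. The cost $c$ is $2$-Lipschitz in each variable and is at most $\sfd^2/2r$. So Kantorovich duality gives a bounded $2$-Lipschitz function $\varphi$ with
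\[
\E_0\varphi=0,\qquad\E_rQ_r\varphi\ge W^2/2r-o(t).
\]
Define $G_s=Q_s\varphi-s/2$ for $s\in\R$, and $m(s)=\E_sG_s$ for $s\in[0,r]$. Then
\begin{equation}\label{eq:ends}
m(0)=0,\qquad m(r)\ge W-r_0-o(t)\ge-Ct.
\end{equation}

\smallskip\noindent\emph{Step 2: almost equality in the semigroup estimates.}
For a bounded Borel function $f$, let $\dot\E_sf$ be the derivative of $s\mapsto\E_sf$, when it exists. By the reverse Poincar\'e inequality in \eqref{eq:rev} and Riesz's theorem, there is $\ell_s\in L^2(\mu_s)$ such that
\[
\dot\E_sf=\E_s[\ell_sf]\ \text{ for all such }f,\qquad\eps^2\,\E_s\ell_s^2\le1+Ct.
\]
The same inequality shows that $s\mapsto\mu_s$ is Lipschitz in total variation. Let $S_s(x)$ be bounded, Borel, and Lipschitz in $s$ uniformly in $x$. Then $s\mapsto\E_sS_s$ is Lipschitz. Since $\mu_s\ll\mm$, Fubini's theorem and dominated convergence show that, for a.e.\ $s$, $\dot\E_sS_s$ exists and
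\begin{equation}\label{eq:chain}
\frac\d{\d s}\E_sS_s=\E_s[\partial_sS_s]+\dot\E_sS_s=\E_s[\partial_sS_s+\ell_sS_s].
\end{equation}

Set
\[
A_s=G_s/\eps,\qquad\beta_s=1+\partial_sG_s,\qquad g_s=|DG_s|,\qquad j_s=\tfrac12(1-g_s^2)-\beta_s.
\]
We have $g_s\le4$, and $0\le j_s\le8$ by \eqref{eq:HJ}. Formula \eqref{eq:chain} gives
\begin{equation}\label{eq:mprime}
-m'(s)=\E_s\bigl[j_s+\tfrac12(1+g_s^2)\bigr]-\dot\E_sG_s\ge\E_s\bigl[j_s+\tfrac12(1-g_s)^2\bigr]-Ct,
\end{equation}
where we used $\dot\E_sG_s\le\e^{-K't}\E_sg_s$ from \eqref{eq:grad}. In particular $m'\le Ct$, and then $|m|\le Ct$ by \eqref{eq:ends}. Since $\beta_s^2\le C(j_s+(1-g_s)^2)$, integration of \eqref{eq:mprime} yields
\begin{equation}\label{eq:beta}
\int_0^r\E_s\beta_s^2\,\d s\le Ct.
\end{equation}
The Poincar\'e inequality and $|m|\le Ct$ give $\E_sA_s^2\le\E_sg_s^2+Ct\le C$. Expanding the square and using the identity in \eqref{eq:mprime}, we get
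\begin{equation}\label{eq:score}
\E_s(\eps\ell_s-A_s)^2\le1+\E_sg_s^2-2\dot\E_sG_s+Ct\le Ct-2m'(s).
\end{equation}
By \eqref{eq:ends}, the integral of the right hand side over $[0,r]$ is at most $Ct$.

\smallskip\noindent\emph{Step 3: a $1$-Lipschitz function.}
Since $\partial_sG_s\le-1/2$, for every $a\in\R$ and $x\in X$ there is a unique time $T_a(x)$ with $A_{T_a(x)}(x)=a$. By \eqref{eq:HL} we have $G_{s+\sfd(x,x')}(x')\le G_s(x)$, so $T_a$ is $1$-Lipschitz on $X$. Also $|T_a|\le2\sup|\varphi|+2\eps|a|$. Therefore
\[
u(x):=\int_\R T_a(x)\,\d\mathcal N(a)
\]
is bounded and $1$-Lipschitz.

The map $a\mapsto T_a(x)$ is decreasing and $2\eps$-Lipschitz. So $f_x(a):=T_a(x)+\eps a$ is $\eps$-Lipschitz, and it satisfies
\[
\bar f_x=u(x),\qquad f_x(A_s(x))=s+G_s(x).
\]
Let $k_x$ be given by \eqref{eq:steinsol} with $f=f_x$. Write $k$ and $k'$ for the functions $x\mapsto k_x(A_s(x))$ and $x\mapsto k_x'(A_s(x))$. Apply \eqref{eq:chain} to $S_s=\eps k$, for which $\partial_sS_s=(\beta_s-1)k'$. Using \eqref{eq:stein} we obtain, for a.e.\ $s$,
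\begin{equation}\label{eq:key}
s+m(s)-\E_su=-\eps\frac\d{\d s}\E_sk+\E_s[\beta_sk']+\E_s[(\eps\ell_s-A_s)k].
\end{equation}

\smallskip\noindent\emph{Step 4: smallness of the solution of Stein's equation.}
Let $b_s=(|k|+|k'|)/\eps$, so that $b_s\le3$. We claim that, for every compact $J\subset(0,r_0)$,
\begin{equation}\label{eq:b}
\int_J\E_sb_s^2\,\d s\longrightarrow0.
\end{equation}
Fix $\Lambda>0$. The derivative of $s\mapsto f_x(A_s(x))$ is $\beta_s(x)$. Hence, if $|A_s(x)|\le\Lambda$,
\[
\frac1\eps\int_{-\Lambda}^\Lambda|f_x'(a)|\,\d a\le\frac1\eps\int_{|s'-s|\le4\Lambda\eps}|\beta_{s'}(x)|\,\d s'=:Y_s(x).
\]
For $s\in J$ and $t$ small, these times $s'$ lie in $(0,r)$. The Harnack inequality in \eqref{eq:rev} gives $(\E_s|\beta_{s'}|)^2\le C_\Lambda\E_{s'}\beta_{s'}^2$. Thus $\int_J\E_sY_s\,\d s\to0$ by \eqref{eq:beta}.

Next, $f_x/\eps$ is $1$-Lipschitz. Dominated convergence in \eqref{eq:steinsol} and the equation in \eqref{eq:stein} therefore give the following. For all $\Lambda_0,\delta_0>0$ there are $\Lambda\ge\Lambda_0$ and $\delta>0$, independent of $x$ and $t$, such that
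\[
\int_{-\Lambda}^\Lambda|f_x'|\le\delta\eps\qquad\Longrightarrow\qquad|k_x|+|k_x'|\le\delta_0\eps\ \text{ on }[-\Lambda_0,\Lambda_0].
\]
So $b_s\le\delta_0$ unless $|A_s|>\Lambda_0$ or $Y_s>\delta$. Since $\E_sA_s^2\le C$, the $\limsup$ of the integral in \eqref{eq:b} is at most $C\delta_0^2+C\Lambda_0^{-2}$. This proves the claim.

\smallskip\noindent\emph{Step 5: conclusion.}
Let $\eta\in C_c^\infty(0,r_0)$ with $0\le\eta\le1$. Multiply \eqref{eq:key} by $\eta'$ and integrate, moving the derivative in the first term on the right onto $\eta'$. By the Cauchy--Schwarz inequality, \eqref{eq:beta}, \eqref{eq:score} and \eqref{eq:b},
\[
\Bigl|\int\eta'(s)\bigl(s+m(s)-\E_su\bigr)\,\d s\Bigr|\le C_\eta(\eps^2+\eps\sqrt t)\Bigl(\int_{\supp\eta}\E_sb_s^2\,\d s\Bigr)^{1/2}=o(t).
\]
By \eqref{eq:lip}, the function $s\mapsto\E_su=P_tu(\gamma_s)$ is $\e^{-Kt}$-Lipschitz. Integrating by parts we get $\int\eta\,m'\le-Kt\int\eta+o(t)$. Since $m'\le Ct$, it follows from \eqref{eq:ends} that
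\[
W-r_0\le m(r)+o(t)\le-Kt\int\eta+Ct\int_0^{r_0}(1-\eta)+o(t),
\]
with $C$ independent of $\eta$. Dividing by $t$, letting $t\downarrow0$ and then $\eta\uparrow1$ proves \eqref{eq:claim}.

Finally, let $\pi$ be an optimal coupling of $\nu_0,\nu_1\in\mathscr P_2(X)$. By convexity,
\[
W_2^2(\HH_t\nu_0,\HH_t\nu_1)\le\int W_2^2(\HH_t\delta_x,\HH_t\delta_y)\,\d\pi(x,y),
\]
and the integrand is at most $\e^{-2K't}\sfd^2(x,y)$. By \eqref{eq:claim} and Fatou's lemma, the upper right derivative of the left hand side at $t=0$ is at most $-2KW_2^2(\nu_0,\nu_1)$. By the semigroup property, the continuous function $t\mapsto\e^{2Kt}W_2^2(\HH_t\nu_0,\HH_t\nu_1)$ is nonincreasing.
\end{proof}

\section{Equivalence of contraction and $RCD(K,\infty)$}\label{sec:equiv}

In this section we prove Theorem~\ref{thm:main}. That (i) implies the other three conditions was recalled in Section~\ref{sec:prel}. Each of (ii), (iii) and (iv) implies \eqref{eq:L}, so in each case $\Ch$ is quadratic by Theorem~\ref{thm:linear}. In particular (ii) implies (i).

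\smallskip\noindent\emph{(iii) implies (i).}
We now know that $\h_t$ is linear and self-adjoint. By Theorem~\ref{thm:BE} it suffices to check \eqref{eq:BE}. This is the duality argument of \cite{Kuw,AGSbe}, which we recall.

Fix $t>0$. If $f_0,f_1\in\mathcal A$ are concentrated on $B_r(x)$ and $B_{r'}(y)$, then \eqref{eq:contr} and $W_2\le W_p$ give
\[
W_2((\h_tf_0)\mm,(\h_tf_1)\mm)\le\e^{-Kt}(\sfd(x,y)+r+r').
\]
So, as $r\downarrow0$, the measures $(\h_tf_0)\mm$ converge in the bounded Lipschitz distance to a probability measure $p_x$, uniformly in the choice of $f_0$ and $x$. Moreover $W_2(p_x,p_y)\le\e^{-Kt}\sfd(x,y)$. By self-adjointness, $P\varphi(x):=\int\varphi\,\d p_x$ is a representative of $\h_t\varphi$ for $\varphi\in\Lip_{bs}(X)$. By a monotone class argument the same holds for bounded Borel $\varphi$ with bounded support.

For $\varphi\in\Lip_{bs}(X)$ put $L_\delta(x)=\sup_{0<\sfd(x,y)<\delta}|\varphi(x)-\varphi(y)|/\sfd(x,y)$. Integrating against an optimal coupling of $p_x$ and $p_y$ gives
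\[
|P\varphi(x)-P\varphi(y)|\le\bigl(P(L_\delta^2)(x)\bigr)^{1/2}W_2(p_x,p_y)+2\delta^{-2}\sup|\varphi|\,W_2^2(p_x,p_y).
\]
Divide by $\sfd(x,y)$, let $y\to x$, and then let $\delta\downarrow0$. We obtain $\wg{\h_t\varphi}^2\le\e^{-2Kt}\h_t(|D\varphi|^2)$. Now (S3), (S2) and the $L^1$-continuity of $\h_t$ give \eqref{eq:BE}.

\smallskip\noindent\emph{(iv) implies (i).}
Since $\Ch$ is quadratic, the space is $RCD(K',\infty)$. Apply \eqref{eq:contr} to normalized indicators of balls shrinking to two points, and use $W_1\le W_p$ and the continuity of $P_tu$. This gives \eqref{eq:lip}. By Theorem~\ref{thm:W1}, $\h_t$ is $K$-contractive in $W_2$. As $RCD(K',\infty)$ spaces have the Sobolev-to-Lipschitz property, (iii) holds, and hence so does (i).\qed

\section{Consequences and remarks}\label{sec:last}

We end with two special cases and with comments on the hypotheses. On a reversible Finsler manifold with a smooth positive measure, the weak gradient of a smooth function is the dual norm of its differential. So $\Ch$ is quadratic only in the Riemannian case.

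\begin{corollary}
A complete reversible Finsler manifold with a smooth positive measure satisfies \eqref{eq:L} only if it is Riemannian. On $\R^n$ with Lebesgue measure and any non-Euclidean norm, there are no $t>0$ and $p,q\in[1,\infty]$ for which $\h_t$ is Lipschitz on $\mathcal A$ from $W_p$ to $W_q$.
\end{corollary}

\begin{proof}
Both statements follow from Theorem~\ref{thm:linear}. For the second, dilations turn a Lipschitz bound at one time into the same bound at all times.
\end{proof}

It is observed in \cite[Section~7]{AGMR} that $RCD(K,\infty)$ implies the lower bound $K$ for the coarse Ricci curvature of Ollivier \cite{Oll}. Theorems~\ref{thm:W1} and~\ref{thm:main} give the following converse.

\begin{corollary}
An $RCD(K',\infty)$ space is $RCD(K,\infty)$ if and only if
\[
W_1(\HH_t\delta_x,\HH_t\delta_y)\le\e^{-Kt}\sfd(x,y)\qquad\forall x,y\in X,\ t>0.
\]
\end{corollary}

\begin{remark}{\rm
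The Sobolev-to-Lipschitz property in (iii) cannot be replaced by the assumption that $X$ is geodesic. Take $X=[0,1]$ with a finite measure concentrated on the rationals and charging each of them. Test plans are then concentrated on constant curves, so $\Ch=0$ and $\h_t$ is the identity. This flow is $0$-contractive in every $W_p$. However, the Sobolev-to-Lipschitz property fails, so the space is not $RCD(K,\infty)$ for any $K$.}
\end{remark}

\begin{remark}\label{rem:open}{\rm
For $p\in[1,2)$ we have not been able to replace the a priori bound in (iv) by the Sobolev-to-Lipschitz property. Theorem~\ref{thm:linear} does give linearity in this range. What remains open is whether a linear heat flow that is contractive in $W_p$, on a space with the Sobolev-to-Lipschitz property, must satisfy \eqref{eq:BE} with some constant. By Theorem~\ref{thm:main}, any constant would then improve to $K$.}
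\end{remark}

\end{document}
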